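\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathscr A}
\newcommand{\Br}{\mathfrak B}
\newcommand{\HH}{\mathcal H}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}

\title[A uniform spectral gap for random braids]
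{A uniform spectral gap for random braids and anyon chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Jones representation at $e^{2\pi i/r}$, where $r\ge5$ and $r\ne6,10$,
maps the braid group on $n$ strands onto a dense subgroup of a compact group
$K_n$ whose dimension is exponential in $n$. We prove that the standard
generators have a spectral gap which depends neither on $n$ nor on the
representation of $K_n$. In particular, the simple random walk on $K_n$ has a
gap of exact order $1/n$. This is deduced from a uniform gap for local random
circuits on the anyon chain of an arbitrary unitary fusion category. The proof
treats the fourth moment by commuting squares, and passes to all
representations by an inequality for the Casimir element. As consequences,
random braids of depth $O(nt)$ are approximate $t$-designs for every $t$, their
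complexity grows linearly for an exponentially long time, and we obtain the
limit law of the modulus of their Jones polynomial.
\end{abstract}

\maketitle

\section{Introduction}

Jones \cite{J1,J2} attached to each root of unity $q=e^{2\pi i/r}$ a unitary
representation $\rho$ of the braid group $\Br_n$, whose matrix coefficients
compute values of the Jones polynomial. Freedman, Larsen and Wang \cite{FLW}
proved that, apart from a few values of $r$, the closure $K_n$ of its image
contains the special unitary group of every irreducible summand. Thus a long
random braid resembles a Haar distributed element of $K_n$. The speed of this
convergence is governed by the spectral gap of the generators
$\sigma_1,\dots,\sigma_{n-1}$. For a fixed $n$, the theorems of Bourgain and
Gamburd \cite{BG1,BG2} give a gap on each summand, but they do not control its
dependence on $n$.

The corresponding problem for random quantum circuits on $n$ qubits has been
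studied intensively. Brand\~ao, Harrow and Horodecki \cite{BHH} bounded the gap
in the representation $g^{\otimes t}\otimes\bar g^{\otimes t}$ by an inverse
polynomial in $n$ and $t$, and raised the problem of the optimal dependence on
$t$. Their exponent was lowered in \cite{Haf,HLT}. Chen, Haah, Haferkamp, Liu,
Metger and Tan \cite{CHH} removed the dependence on $t$ in an exponentially
large range of $t$, and Baer and Haah \cite{BH} recently obtained a constant
gap for brickwork circuits on qubits in all representations. For braids, Mann
and Bremner \cite{MB} used \cite{BHH} to obtain approximate $t$-designs, with
bounds which deteriorate polynomially in $t$.

This leaves the question whether random braids have a gap independent of $t$,
and whether it has the optimal order in $n$. The known proofs of independence
of $t$ rely on Pauli operators, Clifford gates or reversible circuits, hence on
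a factorization of the Hilbert space into qubits. The Jones representation has
no such factorization: the dimensions of its summands grow like
$(2\cos(\pi/r))^n$. To our knowledge, not even an inverse polynomial bound valid
for all representations of $K_n$ was known.

We answer both parts of the question affirmatively. For $r\ge5$, $r\ne6,10$,
there is a constant $c=c(r)>0$ such that
\begin{equation}\label{intro}
\sum_{i=1}^{n-1}\|\psi-\pi(\sigma_i)\psi\|^2\ \ge\ c\,\|\psi\|^2
\end{equation}
for all $n\ge3$, all nontrivial irreducible representations $\pi$ of $K_n$ and
all vectors $\psi$. The constant cannot be replaced by an unbounded function of
$n$ (cf.~Theorem~\ref{main2}). Behind \eqref{intro} is a result which involves
no braiding. For any unitary fusion category and any object $X$ of dimension
greater than one, local Haar random gates in $\End(X^{\otimes n})$ have a gap
independent of $n$ and of the representation (cf.~Theorem~\ref{main1}). This
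covers Fibonacci anyons, circuits with a finite symmetry group, and ordinary
circuits of any local dimension.

The main new ingredient is a transfer principle: a gap in the single
representation $g^{\otimes4}\otimes\bar g^{\otimes4}$ implies a gap in all
representations, with a loss only logarithmic in the dimension
(cf.~Proposition~\ref{transfer}). Haah, Liu and Tan \cite{HLT} observed that the
mean square of a random Pauli generator is a Casimir operator, which yields a
gap of order $1/t$. We show that the fourth moment of a generator is at most a
constant times the square of its second moment, in every irreducible
representation (cf.~Lemma~\ref{kurt}). The Paley--Zygmund argument then removes
the factor $1/t$. The remaining tools are adapted from earlier work. The
approximate orthogonality of permutations and the gluing of overlapping
intervals come from \cite{BHH,Na}, and we combine them with an index inequality
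in the style of Pimsner and Popa \cite{PP}. The logarithmic loss is removed by
a finite size criterion due to Knabe, Gosset, Lemm and Mozgunov
\cite{Kn,GM,LM}. Such criteria were applied to circuits in \cite{CHH}, and the
passage from Haar gates to algebraic gates follows \cite{BHH}.

The sections are arranged as follows. Section~2 introduces anyon chains and
their gate groups. In Section~3, we estimate the gap of the fourth moment. The
transfer principle is proved in Section~4, and the uniform gap for anyon chains
in Section~5. In Section~6, we turn to the Jones representation and prove
\eqref{intro}. Section~7 contains the applications to designs, to the Jones
polynomial, to complexity and to approximation by braids.

\section{Anyon chains and their gate groups}

In Sections 2, 3 and 5, $\mathcal C$ is a unitary fusion category
(see \cite{EGNO,Tu}), and $X$ is an object of quantum dimension $d>1$. Simple
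objects are denoted by $a,a'$, and their quantum dimensions by $d_a\ge1$.
Representations of compact groups are continuous and unitary. If $L$ is a closed
subgroup, then $\Pi_L$ is the orthogonal projection onto the $L$-fixed vectors
of the representation under discussion.

\begin{definition}
Let $\A_n=\End(X^{\otimes n})$, and let $\tau$ be its categorical trace,
normalized by $\tau(1)=1$. For an interval $I\subset[1,n]$, let
$\A_I=1\otimes\End(X^{\otimes|I|})\otimes1\subset\A_n$ be the subalgebra
supported on $I$. The family $(\A_I)$ is called the {\it anyon chain} of $X$.
\end{definition}

Let $D_a(\ell)$ be the multiplicity of $a$ in $X^{\otimes\ell}$. If $A,B,C$ are
consecutive adjacent intervals, we write $AB$, $BC$ and $ABC$ for their unions.
The following facts are standard.

\begin{lemma}\label{basic}
\begin{enumerate}
\item $\A_I\subset\A_J$ if $I\subset J$, and $\A_I$ commutes with $\A_J$ if
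$I\cap J=\emptyset$.
\item If $|I|=\ell$, then $\A_I\cong\bigoplus_aM_{D_a(\ell)}(\C)$, summed over
the $a$ with $D_a(\ell)\ne0$. A minimal projection of the block $a$ has trace
$w_a=d_a/d^\ell$. In particular, $\sum_aD_a(\ell)\le d^\ell$.
\item The $\tau$-preserving conditional expectation $E:\A_{ABC}\to\A_{BC}$ maps
$\A_{AB}$ into $\A_B$.
\end{enumerate}
\end{lemma}

For (3), note that $E$ is the normalized partial trace over $X^{\otimes|A|}$.
The finiteness of $\mathcal C$ enters only through the next lemma.

\begin{lemma}\label{PF}
There is $\kappa>0$ such that the numbers
$$
\eps_\ell=\sup\Big|\frac{D_a(\ell')}{\kappa\,d_a\,d^{\ell'}}-1\Big|,\qquad
\eta_\ell=\sup\frac1{D_a(\ell')}
$$
tend to $0$ as $\ell\to\infty$. Both suprema are over all $\ell'\ge\ell$ and all
$a$ with $D_a(\ell')\ne0$.
\end{lemma}

\begin{proof}
Let $N_a^{a'}$ be the multiplicity of $a'$ in $a\otimes X$. The matrix
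$P(a,a')=N_a^{a'}d_{a'}/(d\,d_a)$ is stochastic, and
$P^\ell(\mathbf 1,a)=D_a(\ell)d_a/d^\ell$. Since $N_a^{a'}$ is also the
multiplicity of $a$ in $a'\otimes X^*$, the positive measure $(d_a^2)$ is
stationary. So every state is recurrent, and the states accessible from
$\mathbf 1$ form an irreducible class $S$, say of period $p$. Put
$\kappa=p/\sum_{a\in S}d_a^2$. By the convergence theorem for finite Markov
chains, $P^\ell(\mathbf 1,a)\to\kappa d_a^2$ as $\ell$ runs through the residue
class modulo $p$ in which $a$ can be reached. This gives $\eps_\ell\to0$, and
$\eta_\ell\to0$ follows because $d>1$.
\end{proof}

\begin{definition}\label{gates}
The {\it gate group} $G_I\cong\prod_a\SU(D_a(|I|))$ is the commutator subgroup
of the unitary group of $\A_I$. We write $\Pi_I=\Pi_{G_I}$ and $G_n=G_{[1,n]}$.
For $k\le|J|$ and a representation of $G_J$, put
$$
H_J^{(k)}=\sum_{I\subset J,\ |I|=k}(1-\Pi_I).
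$$
\end{definition}

Clearly $G_I\subset G_J$ for $I\subset J$. The operator
$1-H^{(k)}_{[1,n]}/(n-k+1)$ is the transition operator of the walk on $G_n$
which applies a Haar random gate to a random interval of length $k$.

\begin{example}\label{ex}
(1) If $\mathcal C$ is the category of Hilbert spaces and $X=\C^N$, then
$G_n=\SU(N^n)$, and we have the usual local random circuit.

(2) If $\mathcal C$ is the representation category of a finite group, then the
gates commute with the diagonal action of this group.

(3) If $\mathcal C$ is the category of $\SU(2)$ at level $r-2$, with $r\ge4$,
and $X$ is its fundamental object, then $d=2\cos(\pi/r)$ and $\A_n$ is the
algebra of Jones \cite{J1}. It is generated by $1$ and projections
$e_i\in\A_{[i,i+1]}$ with $e_ie_{i\pm1}e_i=d^{-2}e_i$. Here $p=2$ and
$\kappa=4r^{-1}\sin^2(\pi/r)$.
\end{example}

\section{A gap for the fourth moment}

This section bounds the gap of $H^{(k)}_J$ in one particular representation.
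Let $\HH$ be a finite dimensional unital $*$-representation of $\A_J$. We equip
$\End(\HH)$ and its tensor powers with the Hilbert--Schmidt inner product, and
norms of maps between these spaces are the corresponding operator norms. The
{\it fourth moment representation} of $G_J$ is $\End(\HH^{\otimes4})$, with $g$
acting as conjugation by $g^{\otimes4}$.

We begin with the first moment. For $I\subset J$, let $e^a_{ij}$ be matrix
units of $\A_I$, let $1_a$ be the unit of the block $a$, and abbreviate
$D_a=D_a(|I|)$. The orthogonal projection of $\End(\HH)$ onto the commutant of
$\A_I$ is
$$
F_I(z)=\sum_a\frac1{D_a}\sum_{i,j}e^a_{ij}\,z\,e^a_{ji}.
$$
Put $\|x\|_2^2=\tau(x^*x)$, and define $\Phi_I(z)=\sum_uuzu^*$, where $u$ runs
over any orthonormal basis of $\A_I$ for this norm. The basis
$w_a^{-1/2}e^a_{ij}$ shows that $\Phi_I$ is self-adjoint and that
\begin{equation}\label{zeta}
\Phi_I(z)=\zeta_IF_I(z),\qquad \zeta_I=\sum_a\frac{D_a}{w_a}1_a,\qquad
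\Big\|\frac{\zeta_I}{\kappa d^{2|I|}}-1\Big\|\le\eps_{|I|}.
\end{equation}

\begin{lemma}\label{frame}
Let $u$ and $v$ run over orthonormal bases of $\A_{AB}$ and $\A_{BC}$,
respectively. For any scalars $\alpha_{uv}$, we have
$\|\sum\alpha_{uv}uv\|_2^2\le\|\zeta_B\|\sum|\alpha_{uv}|^2$.
\end{lemma}

\begin{proof}
Put $y_u=\sum_v\alpha_{uv}v\in\A_{BC}$. Then
\begin{equation}\label{expand}
\Big\|\sum_uuy_u\Big\|_2^2=\sum_{u,u'}\tau\big(y_u^*E(u^*u')y_{u'}\big).
\end{equation}
By Lemma~\ref{basic}(3), $M=(E(u^*u'))_{u,u'}$ is a positive matrix with
entries in $\A_B$, and $(\id\otimes\tau)(M)=1$. Hence its component $M_a$ in the
block $a$ of $\A_B$ satisfies $w_a(\id\otimes\Tr)(M_a)\le1$. Now
$D_a^{-1}(\id\otimes\Tr)(M_a)\otimes1$ is the average of the $D_a^2$ conjugates
of $M_a$ by the clock and shift matrices, and $M_a$ is one of these conjugates.
Thus
$$
M_a\le D_a(\id\otimes\Tr)(M_a)\otimes1\le D_a/w_a .
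$$
So $M\le\|\zeta_B\|$, and \eqref{expand} is at most
$\|\zeta_B\|\sum_u\|y_u\|_2^2$.
\end{proof}

\begin{proposition}\label{glue1}
If $ABC\subset J$ and $\eps:=\eps_{|B|}\le1$, then
$\|F_{AB}F_{BC}-F_{ABC}\|\le10\eps$.
\end{proposition}

\begin{proof}
By Lemma~\ref{frame}, the operator
$\|\zeta_B\|-\sum_{u,v}|uv\rangle\langle uv|$ on $(\A_{ABC},\|\cdot\|_2)$ is
positive, hence a sum of operators $|y\rangle\langle y|$. Apply the linear map
which sends $|x\rangle\langle x'|$ to the map $z\mapsto xzx'^*$. We find that
$\|\zeta_B\|\Phi_{ABC}-\Phi_{AB}\Phi_{BC}$ is completely positive. Put
$\widetilde\Phi_I=\Phi_I/(\kappa d^{2|I|})$ and
$\lambda=\|\zeta_B\|/(\kappa d^{2|B|})$. Since $|AB|+|BC|=|B|+|ABC|$, the map
$$
\Psi=\lambda\widetilde\Phi_{ABC}-\widetilde\Phi_{AB}\widetilde\Phi_{BC}
$$
has the form $\Psi(z)=\sum_yyzy^*$. By \eqref{zeta}, both
$\Psi(1)=\sum yy^*$ and $\Psi^*(1)=\sum y^*y$ are at most
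$(1+\eps)^2-(1-\eps)^2=4\eps$. The Cauchy--Schwarz inequality gives
$$
|\langle z',\Psi(z)\rangle|=\Big|\sum_y\langle y^*z',zy^*\rangle\Big|
\le4\eps\,\|z'\|\,\|z\|,
$$
so $\|\Psi\|\le4\eps$. Again by \eqref{zeta}, we have $|\lambda-1|\le\eps$, and
$\|\widetilde\Phi_I-F_I\|\le\eps$ for $I\supset B$. Therefore $\Psi$ differs
from $F_{ABC}-F_{AB}F_{BC}$ by at most $2(2\eps+\eps^2)\le6\eps$.
\end{proof}

For $s$ in the symmetric group $\mathfrak S_4$, let $R_s$ be right
multiplication on $\End(\HH^{\otimes4})$ by the corresponding permutation of the
tensor factors. Then $F_I^s=R_sF_I^{\otimes4}R_s^{-1}$ is an orthogonal
projection.

\begin{lemma}\label{perm}
Suppose $\eta:=\eta_{|I|}<1/23$. In the fourth moment representation,
\begin{enumerate}
\item $\|F_I^sF_I^{s'}\|\le\eta$ for $s\ne s'$;
\item $\|\Pi_I-\sum_{s}F_I^s\|\le23\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\HH=\bigoplus_aV_a\otimes W_a$, where $V_a=\C^{D_a}$ are the simple
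$\A_I$-modules. For $\mathbf a=(a_1,\dots,a_4)$, let
$V_{\mathbf a}=V_{a_1}\otimes\cdots\otimes V_{a_4}$, and define $W_{\mathbf a}$
likewise. All the projections preserve each summand
$\Hom(V_{\mathbf a},V_{\mathbf a'})\otimes\Hom(W_{\mathbf a},W_{\mathbf a'})$,
and act on its first factor only. There, $F_I^s$ is zero unless $s$ carries
$\mathbf a$ to $\mathbf a'$. In that case it is the projection onto the
permutation map $\hat s:V_{\mathbf a}\to V_{\mathbf a'}$.

Since $D_a>4$, the centre of $\SU(D_a)$ shows that a nonzero $G_I$-invariant
map $V_{\mathbf a}\to V_{\mathbf a'}$ exists only if $\mathbf a'$ is a
rearrangement of $\mathbf a$. By Schur--Weyl duality, the invariant maps are
then spanned by the $\hat s$. After normalization, the inner product of $\hat s$
and $\hat s'$ is the product of $D_a^{1-l}$ over the cycles of $s^{-1}s'$, where
$l$ is the length of the cycle and $a$ is its label. This is at most $\eta$ if
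$s\ne s'$, which proves (1). It follows that the Gram matrix of the normalized
maps $\hat s$ is within $23\eta$ of the identity. Its eigenvalues are the
nonzero eigenvalues of $\sum_sF_I^s$, whence (2).
\end{proof}

By Lemma~\ref{PF}, we can fix an integer $b\ge2$ such that
\begin{equation}\label{choice}
644\,\eta_b+960\,\eps_b\le1/10.
\end{equation}
From now on, $H_J$ stands for $H_J^{(b+1)}$.

\begin{proposition}\label{glue4}
If $|B|\ge b$, then $\|\Pi_{AB}\Pi_{BC}-\Pi_{ABC}\|\le1/10$ in the fourth moment
representation.
\end{proposition}

\begin{proof}
By Lemma~\ref{perm}(2), $\Pi_{AB}\Pi_{BC}$ is within $69\eta_b$ of
$\sum_{s,s'}F_{AB}^sF_{BC}^{s'}$, and $\Pi_{ABC}$ is within $23\eta_b$ of
$\sum_sF^s_{ABC}$. For each of the $552$ pairs with $s\ne s'$, the operator
$$
F_{AB}^sF_{BC}^{s'}=F_{AB}^s\,F_B^sF_B^{s'}\,F_{BC}^{s'}
$$
has norm at most $\eta_b$. For each of the $24$ pairs with $s=s'$,
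Proposition~\ref{glue1} gives
$$
\|F_{AB}^sF_{BC}^s-F_{ABC}^s\|
=\|(F_{AB}F_{BC})^{\otimes4}-F_{ABC}^{\otimes4}\|\le40\eps_b .
$$
The sum of these errors is the left-hand side of \eqref{choice}.
\end{proof}

\begin{theorem}\label{gap4}
If $|J|=m+b$ with $m\ge1$, then $H_J\ge\frac9{10}m^{-1/4}(1-\Pi_J)$ in the
fourth moment representation.
\end{theorem}

\begin{proof}
We show that $H_J\ge(9/10)^{\lceil\log_2m\rceil}(1-\Pi_J)$, which suffices since
$\log_2(10/9)<1/4$. For $m=1$ we have equality. For $m>1$, write $J=ABC$ with
$|A|=\lceil m/2\rceil$, $|B|=b$ and $|C|=\lfloor m/2\rfloor$. An interval of
length $b+1$ in $J$ lies in exactly one of $AB$ and $BC$, so
$H_J=H_{AB}+H_{BC}$. By induction,
$$
H_J\ge(9/10)^{\lceil\log_2m\rceil-1}\big((1-\Pi_{AB})+(1-\Pi_{BC})\big).
$$
The projections $P=\Pi_{AB}-\Pi_J$ and $Q=\Pi_{BC}-\Pi_J$ satisfy
$\|PQ\|\le1/10$ by Proposition~\ref{glue4}. Hence $\|P+Q\|\le11/10$, and
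$(1-\Pi_{AB})+(1-\Pi_{BC})\ge\frac9{10}(1-\Pi_J)$.
\end{proof}

\section{From the fourth moment to all representations}

The results of this section do not refer to a chain. Let
$\A=\bigoplus_aM_{D_a}(\C)$ with all $D_a\ge2$, and put
$$
G=\prod_a\SU(D_a),\qquad \HH=\bigoplus_a\C^{D_a},\qquad D=\dim\HH .
$$

\begin{definition}
A Hermitian element $y=(y_a)\in\A$ is {\it balanced} if its eigenvalues lie in
$\{0,\pm1\}$, and $\Tr y_a=0$ and $\Tr y_a^2\ge\frac23D_a$ for all $a$.
\end{definition}

Balanced elements exist: in each block, take alternating signs on the diagonal,
followed by one zero if $D_a$ is odd. A balanced element remains balanced under
any unital inclusion of $\A$ in a larger finite dimensional $C^*$-algebra.

Let $\pi$ be an irreducible representation of $G$, and let $\tr$ be the
normalized trace on its space. Its derivative on
$\mathfrak g=\bigoplus_a\mathfrak{sl}_{D_a}(\C)$ is denoted by $d\pi$. Choose a
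Hermitian orthonormal basis $(T_\alpha)$ of $\mathfrak g\subset\End(\HH)$. The
Casimir operator $\sum_\alpha d\pi(T_\alpha)^2$ is a scalar, which we denote by
$\Omega$.

\begin{lemma}\label{kurt}
Suppose that $\pi$ is nontrivial and $y$ is balanced. Put $Y=d\pi(y)$ and
$v=\tr Y^2$. Then
$$
v\ge\tfrac23,\qquad \Omega\le\tfrac32Dv,\qquad \tr Y^4\le117\,v^2 .
$$
\end{lemma}

\begin{proof}
First let $G=\SU(D)$, and take $y=\operatorname{diag}(y_1,\dots,y_D)$. The form
$\tr(d\pi(x)d\pi(x'))$ is invariant, so
$$
v=\frac{\Omega}{D^2-1}\Tr y^2\ge\frac23\cdot\frac{\Omega D}{D^2-1}.
$$
This gives $\Omega\le\frac32Dv$. The Casimir eigenvalue increases when a
dominant weight is added to the highest weight, and it equals $j(D-j)(D+1)/D$ on
the $j$-th fundamental weight. Thus $\Omega\ge(D^2-1)/D$ and $v\ge\frac23$.

For the fourth moment, we use the trace computation which underlies
Freudenthal's formula. Let $E_{ij}$ be the image under $d\pi$ of the traceless
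part of the $(i,j)$ matrix unit. Then $E_{ij}^*=E_{ji}$ and
$\sum_{i,j}E_{ij}E_{ji}=\Omega$. Put $\delta_{ij}'=y_i-y_j$. Since
$\sum_iy_i=0$, we have
$$
Y=\frac1D\sum_{y_i>y_j}\delta'_{ij}\,[E_{ij},E_{ji}].
$$
Moreover $E_{ij}Y=(Y-\delta'_{ij})E_{ij}$. By cyclicity of the trace,
\begin{equation}\label{stein}
\tr Y^4=\frac1D\sum_{y_i>y_j}\delta'_{ij}\,
\tr\Big(E_{ij}E_{ji}\big(Y^3-(Y-\delta'_{ij})^3\big)\Big).
\end{equation}
For real $x$ and $0<\delta\le2$,
$$
\delta\big(x^3-(x-\delta)^3\big)=\delta^2(3x^2-3x\delta+\delta^2)
\le\delta^2\big(\tfrac92x^2+\tfrac52\delta^2\big)\le18x^2+40 .
$$
The operators $E_{ij}E_{ji}$ are positive, and those occurring in \eqref{stein}
add up to at most $\Omega$. Hence
$$
\tr Y^4\le\frac\Omega D(18v+40)\le\tfrac32v\,(18v+60v)=117v^2 .
$$

In general, $\pi=\bigotimes_a\pi_a$ and $Y=\sum_aY_a$. With respect to $\tr$,
the commuting operators $Y_a$ are independent and have mean zero. So
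$v=\sum_av_a$, $\Omega=\sum_a\Omega_a$, and
$\tr Y^4=\sum_a\tr Y_a^4+3\sum_{a\ne a'}v_av_{a'}$. The three inequalities
follow from the case of one factor.
\end{proof}

We can now prove the transfer principle.

\begin{proposition}\label{transfer}
Let $L_1,\dots,L_m$ be closed subgroups of $G$, and put
$H=\sum_j(1-\Pi_{L_j})$. Suppose that $L_1$ contains
$\{e^{i\theta y}\mid\theta\in\mathbb R\}$ for some balanced $y$, and that
$H\ge\gamma(1-\Pi_G)$ on $\End(\HH^{\otimes4})$, where $\gamma>0$. Then
$$
H\ \ge\ \frac{1-\Pi_G}{468\,(1+2T)},\qquad T=\frac{\log(8D^4)}{\gamma},
$$
in every representation of $G$.
\end{proposition}

\begin{proof}
It is enough to consider a nontrivial irreducible representation $\pi$. Define
$Y$ and $v$ as in Lemma~\ref{kurt}, and put $\beta=1/(117v)$. Every $L_1$-fixed
vector is killed by $Y$. The polynomial $1-(1-\beta x^2)^2$ vanishes at $0$ and
is at most $1$ everywhere. Therefore
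\begin{equation}\label{PZ}
1-\Pi_{L_1}\ \ge\ 2\beta Y^2-\beta^2Y^4 .
\end{equation}
By Schur's lemma and Lemma~\ref{kurt}, the Haar average of the conjugates of the
right-hand side is the scalar $2\beta v-\beta^2\tr Y^4\ge1/117$.

Let $\nu$ be the law at time $T$ of the walk on $G$ which, for each $j$,
multiplies by a Haar element of $L_j$ at rate one. It acts as $e^{-TH}$ in every
representation. On $\End(\HH^{\otimes4})$, this operator is within
$\eps=1/(8D^4)$ of $\Pi_G$. The same holds on $\mathfrak g^{\otimes t}$ for
$t=2,4$, since both are isomorphic to subrepresentations. Thus
$$
z_t=\int(gyg^{-1})^{\otimes t}\,d\nu(g)-\int(gyg^{-1})^{\otimes t}\,dg
\ \in\ \mathfrak g^{\otimes t}
$$
satisfies $\|z_t\|\le\eps D^{t/2}$. For a multi-index
$\boldsymbol\alpha=(\alpha_1,\dots,\alpha_t)$, put
$M_{\boldsymbol\alpha}=d\pi(T_{\alpha_1})\cdots d\pi(T_{\alpha_t})$. Then
$\sum M_{\boldsymbol\alpha}^*M_{\boldsymbol\alpha}=\Omega^t$. Expand $z_t$ in
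the basis $T_{\alpha_1}\otimes\cdots\otimes T_{\alpha_t}$, and apply the
Cauchy--Schwarz inequality and Lemma~\ref{kurt}. We get
$$
\Big\|\int\pi(g)Y^t\pi(g)^{-1}\,d\nu(g)-\tr Y^t\Big\|
\le\|z_t\|\,\Omega^{t/2}\le\eps\big(\tfrac32D^2v\big)^{t/2}.
$$
Consequently, replacing Haar measure by $\nu$ changes the average of the
right-hand side of \eqref{PZ} by at most
$$
3\eps D^2\beta v+\tfrac94\eps D^4\beta^2v^2\le\frac{4\eps D^4}{117}=\frac1{234}.
$$
For a unit vector $\psi$, we conclude that
\begin{align*}
\frac1{234}&\le\int\|(1-\Pi_{L_1})\pi(g)^{-1}\psi\|^2\,d\nu(g)\\
&\le2\|(1-\Pi_{L_1})\psi\|^2+2\int\|\pi(g)^{-1}\psi-\psi\|^2\,d\nu(g)\\
&\le2\langle\psi,H\psi\rangle+4\langle\psi,(1-e^{-TH})\psi\rangle
\ \le\ (2+4T)\langle\psi,H\psi\rangle .\qedhere
\end{align*}
\end{proof}

\section{The uniform gap for anyon chains}

We return to the chain of Section~2, with $b$ as in \eqref{choice}.

\begin{corollary}\label{local}
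There is $c_0>0$, depending only on $X$ and $b$, such that
$H_J\ge c_0m^{-5/4}(1-\Pi_J)$ in every representation of $G_J$, whenever
$|J|=m+b$ with $m\ge1$.
\end{corollary}

\begin{proof}
Apply Proposition~\ref{transfer} to $\A=\A_J$ and to the groups $G_I$ with
$I\subset J$ and $|I|=b+1$. For $y$, take a balanced element of one of these
$\A_I$. By Theorem~\ref{gap4} we may take $\gamma=\frac9{10}m^{-1/4}$, and
$D\le d^{m+b}$ by Lemma~\ref{basic}(2). Hence $T=O(m^{5/4})$.
\end{proof}

The next lemma is a form of the criterion of Lemm and Mozgunov \cite{LM}. We
prove it, as we need it for open chains with interactions of range $b$.

\begin{lemma}\label{knabe}
Let $h_1,\dots,h_N$ be orthogonal projections such that $h_ih_j=h_jh_i$ for
$|i-j|>b$, and let $s\ge1$ be an integer. Suppose that every sum of at most
$2s-1$ consecutive $h_i$ has no spectrum in $(0,\gamma)$. Then $H=\sum_ih_i$
satisfies
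$$
H^2\ \ge\ \frac{\gamma-10\,b^3s^{-3/2}}{8\sqrt s}\,H .
$$
\end{lemma}

\begin{proof}
Let $\omega_j=\sqrt s+s-|j|$ for $|j|<s$, and $\omega_j=0$ for all other
integers $j$. Put $R(l)=\sum_j\omega_j\omega_{j+l}$. We have
$$
\sum_j\omega_j\ge s^2,\qquad R(0)\le8s^3,\qquad
\sum_j(\omega_{j+1}-\omega_j)^2\le10s .
$$
The last inequality gives
$0\le R(0)-R(l)=\frac12\sum_j(\omega_{j+l}-\omega_j)^2\le5l^2s$.

For $x\in\Z$, let $M_x=\sum_{i=1}^N\omega_{i-x}h_i$. This operator is at least
$\sqrt s$ times a sum of at most $2s-1$ consecutive $h_i$, and has the same
kernel as that sum. So $M_x^2\ge\sqrt s\,\gamma M_x$, and
\begin{equation}\label{kn1}
\sum_xM_x^2\ge s^{5/2}\gamma H .
\end{equation}
On the other hand,
$$
R(0)H^2-\sum_xM_x^2=\sum_{i<j}\big(R(0)-R(j-i)\big)(h_ih_j+h_jh_i).
$$
The terms with $j-i>b$ are positive. For the others, we use
$h_ih_j+h_jh_i\ge-(h_i+h_j)$. Thus the right-hand side is at least $-10b^3sH$.
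Together with \eqref{kn1}, this yields $8s^3H^2\ge(s^{5/2}\gamma-10b^3s)H$.
\end{proof}

Since $5/4<3/2$, we arrive at our first main result.

\begin{theorem}\label{main1}
Let $X$ be an object of quantum dimension greater than one in a unitary fusion
category. For every sufficiently large $k$, there is $c>0$ such that
$$
\sum_{i=1}^{n-k+1}\big(1-\Pi_{[i,i+k-1]}\big)\ \ge\ c\,(1-\Pi_{G_n})
$$
for all $n\ge k$ and all unitary representations of $G_n$.
\end{theorem}

\begin{proof}
Every sufficiently large $k$ has the form $b+1$ with $b$ as in \eqref{choice}.
Put $h_i=1-\Pi_{[i,i+b]}$. By Lemma~\ref{basic}(1), these projections commute
when $|i-j|>b$. By Corollary~\ref{local}, the hypothesis of Lemma~\ref{knabe}
holds for every $s$ with $\gamma=c_0(2s)^{-5/4}$. Fix $s$, independently of $n$
and of the representation, so large that $\gamma>10b^3s^{-3/2}$. Then the nonzero
spectrum of $\sum_ih_i$ is bounded below by a positive constant. By
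Corollary~\ref{local} again, its kernel is the space of $G_n$-fixed vectors.
\end{proof}

Large gates can be exchanged for smaller ones by the following well-known
comparison.

\begin{lemma}\label{compare}
Let $L_1,\dots,L_m$ be closed connected semisimple subgroups of a compact Lie
group $G$, generating a dense subgroup. There is $C$ such that
$1-\Pi_G\le C\sum_j(1-\Pi_{L_j})$ in every representation of $G$.
\end{lemma}

\begin{proof}
The subgroup generated by the $L_j$ is the analytic subgroup whose Lie algebra
is generated by theirs. This Lie algebra is perfect and of compact type, hence
semisimple. So the subgroup is compact, and equals $G$. By Baire's theorem and
compactness, there is $N$ such that every $g\in G$ is a product of $N$ elements
of $\bigcup_jL_j$. Then
$\|\psi-\pi(g)\psi\|\le2N\max_j\|(1-\Pi_{L_j})\psi\|$. Now average over $g$.
\end{proof}

\begin{remark}
By Lemma~\ref{compare}, Theorem~\ref{main1} holds for any $k$ such that the
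gates of length $k$ generate $G_\ell$ for all $\ell\ge k$. In
Example~\ref{ex}(1) one can take $k=2$. This gives another proof of a constant
gap for ordinary circuits (cf.~\cite{BH}). For a continuous symmetry group the
situation is different, because conserved densities relax diffusively; see
\cite{LZ} for the second moment of an $\SU(2)$-symmetric chain.
\end{remark}

\section{Random braids in the Jones representation}

In the last two sections, we fix $r\ge5$ with $r\ne6,10$, put
$q=e^{2\pi i/r}$, and work with the chain of Example~\ref{ex}(3). The {\it Jones
representation} of $\Br_n$ is the homomorphism to the unitary group of $\A_n$
given by
$$
\rho(\sigma_i)=qe_i-(1-e_i),\qquad 1\le i<n.
$$
Note that $\rho(\sigma_i)^{2r}=1$. Let $K_n$ be the closure of $\rho(\Br_n)$.
For a representation $\pi$ of $K_n$, we write $\pi(\sigma_i)$ in place of
$\pi(\rho(\sigma_i))$. We need two known theorems.

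\begin{theorem}\cite[Theorem~0.1]{FLW}\label{FLW}
For $n\ge3$, the group $K_n$ contains $G_n=\prod_a\SU(D_a(n))$.
\end{theorem}

\begin{theorem}\cite{BG1,BG2}\label{BG}
Let $S$ be a finite set of matrices in $\SU(2)$ with algebraic entries,
generating a dense subgroup. There is $C$ such that
$\|(1-\Pi_{\SU(2)})\psi\|^2\le C\sum_{g\in S}\|\psi-\pi(g)\psi\|^2$ for all
representations $\pi$ of $\SU(2)$ and all vectors $\psi$.
\end{theorem}

Let $\Br_n'$ be the commutator subgroup of $\Br_n$. Then
$\rho(\Br_n')\subset G_n$. By Theorem~\ref{FLW} and since $G_n$ is perfect,
$\rho(\Br_n')$ is dense in $G_n$ for $n\ge3$.

\begin{lemma}\label{braidlocal}
For each $k\ge3$, there is $C_k$ such that
$$
\|(1-\Pi_{G_k})\psi\|^2\le C_k\sum_{i=1}^{k-1}\|\psi-\pi(\sigma_i)\psi\|^2
$$
for all representations $\pi$ of $K_k$ and all vectors $\psi$.
\end{lemma}

\begin{proof}
We have $\A_3\cong M_2(\C)\oplus\C$ and $G_3\cong\SU(2)$. In a suitable
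orthonormal basis of the block $M_2(\C)$,
$$
e_1=\begin{pmatrix}1&0\\0&0\end{pmatrix},\qquad
e_2=\frac1{d^2}\begin{pmatrix}1&\sqrt{d^2-1}\\\sqrt{d^2-1}&d^2-1\end{pmatrix}.
$$
So $\rho(\Br_3')$ has algebraic entries. The group $\Br_3'$ is free of rank two,
and its generators are fixed words in $\sigma_1^{\pm1},\sigma_2^{\pm1}$. The
case $k=3$ now follows from Theorem~\ref{BG} and the triangle inequality.

For general $k$, let $N_i$ be the commutator subgroup of
$\langle\sigma_i,\sigma_{i+1}\rangle$, and let $N\subset\Br_k$ be generated by
$N_1,\dots,N_{k-2}$. As $\sigma_i$ and $\sigma_{i+1}$ are conjugate in
$\langle\sigma_i,\sigma_{i+1}\rangle$, both $\sigma_i\sigma_{i+1}^{-1}$ and
$\sigma_i^{-1}\sigma_{i+1}$ lie in $N_i$. Hence
$\sigma_1^{\pm1}\in N\sigma_i^{\pm1}$ for all $i$. Since $\sigma_i$ normalizes
$N_i$, it follows that $\sigma_1$ normalizes $N$. Thus $N$ is normal with cyclic
quotient, and $N=\Br_k'$. Therefore the groups $G_{[i,i+2]}\supset\rho(N_i)$
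generate a dense subgroup of $G_k$. Apply Lemma~\ref{compare}, and then the case
$k=3$ to each interval $[i,i+2]$.
\end{proof}

\begin{theorem}\label{main2}
Let $r\ge5$ and $r\ne6,10$. There is $c=c(r)>0$ such that
\begin{equation}\label{kazhdan}
\sum_{i=1}^{n-1}\|\psi-\pi(\sigma_i)\psi\|^2\ \ge\ c\,\|(1-\Pi_{K_n})\psi\|^2
\end{equation}
for all $n\ge3$, all unitary representations $\pi$ of $K_n$ and all vectors
$\psi$. The spectral gap on $L^2(K_n)$ of the simple random walk with steps
$\rho(\sigma_i)^{\pm1}$ lies between $\frac c{2(n-1)}$ and $\frac2{n-1}$.
\end{theorem}

\begin{proof}
We may assume that $\pi$ is irreducible and nontrivial. As $G_n$ is normal in
$K_n$, either $\Pi_{G_n}=1$ or $\Pi_{G_n}=0$.

In the first case, $\pi$ is trivial on $\rho(\Br_n')$. So all $\sigma_i$ act by
the same scalar, which is a $2r$-th root of unity different from $1$. The
left-hand side of \eqref{kazhdan} is then at least
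$4\sin^2(\pi/2r)\|\psi\|^2$.

In the second case, fix $k\ge3$ for which Theorem~\ref{main1} holds, with
constant $c'$. The finitely many $n<k$ are covered by Lemma~\ref{braidlocal}.
For $n\ge k$, we apply that lemma to every interval of length $k$, and obtain
$$
c'\|\psi\|^2\le\sum_{j=1}^{n-k+1}\|(1-\Pi_{[j,j+k-1]})\psi\|^2
\le kC_k\sum_{i=1}^{n-1}\|\psi-\pi(\sigma_i)\psi\|^2 .
$$
This proves \eqref{kazhdan}.

The Dirichlet form of the walk is the left-hand side of \eqref{kazhdan} divided
by $2(n-1)$, which gives the lower bound for the gap. For the upper bound, let
$K_n$ act by conjugation on $\bigoplus_a\mathfrak{sl}_{D_a(n)}(\C)$, where it has
no nonzero fixed vector. Let $\psi$ be the blockwise traceless part of $e_1$. It
is nonzero because $e_1$ is not central, and it is fixed by $\sigma_i$ for all
$i\ne2$. So the left-hand side of \eqref{kazhdan} is at most $4\|\psi\|^2$.
\end{proof}

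\begin{remark}
We make no attempt to compute $c(r)$, which depends on the constant in
Theorem~\ref{BG}. For $r=10$, the image of $\Br_3$ is finite, so our proof of
Lemma~\ref{braidlocal} does not apply. Theorem~\ref{main1} holds for every
$r\ge4$.
\end{remark}

\section{Designs, Jones polynomials and complexity}

A {\it random layer} is the braid
$$
\prod_{i\text{ odd}}\sigma_i^{\epsilon_i}\prod_{i\text{ even}}\sigma_i^{\epsilon_i},
$$
where the $\epsilon_i$ are independent and uniform in $\{-1,0,1\}$. Let
$\beta_L$ be a product of $L$ independent random layers. We use the
detectability lemma in the following form.

\begin{lemma}\cite{AAV}\label{DL}
Let $Q_1,\dots,Q_N$ be orthogonal projections, each commuting with all but at
most two of the others. If $\sum_i(1-Q_i)\ge\gamma$, then their product, in any
order, has norm at most $(1+\gamma/4)^{-1/2}$.
\end{lemma}

\begin{theorem}\label{layers}
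There is $c_1=c_1(r)>0$ such that
$\|\mathbb E\,\pi(\beta_L)-\Pi_{K_n}\|\le e^{-c_1L}$ for all $n\ge3$, all
$L\ge1$ and all unitary representations $\pi$ of $K_n$.
\end{theorem}

\begin{proof}
We may assume that $L=1$ and that $\pi$ is irreducible and nontrivial. Let $Q_i$
be the projection onto the vectors fixed by $\sigma_i$, and put
$T_i=\frac13(1+\pi(\sigma_i)+\pi(\sigma_i)^{-1})$. Denote by
$Q_{\rm o},T_{\rm o}$ and $Q_{\rm e},T_{\rm e}$ the products over odd and over
even $i$. Then $\mathbb E\,\pi(\beta_1)=T_{\rm o}T_{\rm e}$. By \eqref{kazhdan},
$\sum_i(1-Q_i)\ge c/4$. So Lemma~\ref{DL} gives
\begin{equation}\label{dl}
\|Q_{\rm o}Q_{\rm e}\|\le(1+c/16)^{-1/2}.
\end{equation}
Since $\pi(\sigma_i)^{2r}=1$, the operator $T_{\rm o}$ is the identity on the
range of $Q_{\rm o}$, and has norm at most $\theta=\frac13(1+2\cos(\pi/r))<1$ on
its orthogonal complement. The same holds for $T_{\rm e}$ and $Q_{\rm e}$.

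Let $\psi$ be a unit vector, and put $\psi'=T_{\rm e}\psi$ and
$\delta=1-\|T_{\rm o}\psi'\|^2$. Then $\|(1-Q_{\rm e})\psi\|$ and
$\|(1-Q_{\rm o})\psi'\|$ are at most $\xi=\sqrt{\delta/(1-\theta^2)}$. Hence
$\|\psi'-Q_{\rm e}\psi\|\le\xi$, and
$\|Q_{\rm o}Q_{\rm e}\psi\|\ge\sqrt{1-\delta}-2\xi$. By \eqref{dl}, $\delta$ is
bounded below by a positive constant depending only on $r$.
\end{proof}

Let $V$ be a simple $\A_n$-module, of dimension $D\le2^n$. By
Theorem~\ref{FLW}, the Haar measures of $K_n$ and of $\mathrm U(V)$ have the same
average on $V^{\otimes t}\otimes\overline V^{\otimes t}$. For unit vectors
$x,x'\in V$, Theorem~\ref{layers} therefore gives
\begin{equation}\label{moments}
\Big|\,\mathbb E\,|\langle x',\rho(\beta_L)x\rangle|^{2t}
-\binom{D+t-1}{t}^{-1}\Big|\le e^{-c_1L}.
\end{equation}
A random unitary $g$ on $V$ is an {\it $\eps$-approximate $t$-design} if the
average of conjugation by $g^{\otimes t}$ lies between $1-\eps$ and $1+\eps$
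times its Haar average, in the completely positive order.

We end with four consequences. The last two use the arguments of \cite{BCH} and
\cite{HRC}, respectively.

\begin{corollary}\label{apps}
Let $r\ge5$, $r\ne6,10$, and $n\ge3$.
\begin{enumerate}
\item For every $t\ge1$, $\rho(\beta_L)$ is an $\eps$-approximate $t$-design on
$V$ as soon as $c_1L\ge2nt\log2+\log(1/\eps)$.
\item Let $J$ be the value at $q$ of the Jones polynomial of the plat closure of
$\beta_L$, normalized to be $1$ on the unknot. If $n\to\infty$ through even
integers and $L/n\to\infty$, then $|J|^2$ converges in law to the exponential
distribution with mean $r/(4\sin^2(2\pi/r))$.
\item Let $x\in V$ be a unit vector, and suppose that $t=\lfloor c_1L/2\rfloor$
satisfies $1\le t\le D/4$. With probability at least $1-2^{1-t/2}$, every braid
$\beta'$ with $|\langle\rho(\beta')x,\rho(\beta_L)x\rangle|^2\ge\frac12$ has word
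length greater than $t/(2\log_2(2n))$.
\item For $0<\eps<1$, every element of $K_n$ is within $\eps$, in operator norm,
of the image of a product of $1+\lceil2c_1^{-1}\dim\A_n\cdot\log(5/\eps)\rceil$
layers.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) By \cite[Lemma~4]{BHH}, it suffices that the average of
$g^{\otimes t}\otimes\bar g^{\otimes t}$ be within $\eps D^{-2t}$ of the Haar
average in operator norm. This follows from Theorem~\ref{layers}.

(2) Take $V=\Hom(\mathbf 1,X^{\otimes n})$, and let $x\in V$ be the normalized
product of $n/2$ cups. Then $|J|=d^{n/2-1}|\langle x,\rho(\beta_L)x\rangle|$
(see \cite{AJL}). Put $Z=D\,|\langle x,\rho(\beta_L)x\rangle|^2$. For fixed $t$,
we have $D^te^{-c_1L}\to0$ and $D\to\infty$, so $\mathbb EZ^t\to t!$ by
\eqref{moments}. Thus $Z$ converges to the exponential law of mean one. By
Lemma~\ref{PF} and Example~\ref{ex}(3),
$d^{n-2}/D\to1/(\kappa d^2)=r/(4\sin^2(2\pi/r))$.

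(3) We have $\binom{D+t-1}t\ge(D/t)^t\ge4^t$ and $e^{-c_1L}\le4^{-t}$. By
\eqref{moments} and Markov's inequality, a fixed $\beta'$ satisfies the
inequality in (3) with probability at most $2^{1-t}$. The number of braids of
word length at most $t/(2\log_2(2n))$ is at most $2^{t/2}$.

(4) Let $U$ be the closed ball of radius $\eps/2$ about $1$ in $K_n$, and let
$\mu$ be its Haar measure. Comparing volumes in the normed space $\A_n$, we see
that $K_n$ is covered by at most $(5/\eps)^{2\dim\A_n}$ translates of $U$. So
$e^{-c_1L}<\mu$ for the stated number $L$ of layers. For $g\in K_n$,
Theorem~\ref{layers} in the regular representation $\pi$ gives
$$
\mathbb E\,\langle1_{gU},\pi(\beta_L)1_U\rangle\ge\mu^2-e^{-c_1L}\mu>0 .
$$
Hence $\rho(\beta_L)U$ meets $gU$ for some value of $\beta_L$, and then
$\|\rho(\beta_L)-g\|\le\eps$.
\end{proof}

\end{document}
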